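\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\triplet}{\mathcal W(p)}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\sm}{^{\diamond}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Deformations of logarithmic vertex operator algebras and rigidity of the $ADE$ subalgebras of $\triplet$}
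\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a simple, self-contragredient, $C_2$-cofinite vertex operator algebra of CFT type, not assumed to be rational. We prove that the square-zero extensions of $V$ by any module $M$ are classified by $\Ext^3_V(V,M)$. In particular, the first-order deformations of a logarithmic vertex operator algebra can be computed in its abelian category of modules. As an application we show that all $ADE$ subalgebras $\triplet^\Gamma$ of the triplet vertex algebra are rigid, although $\triplet$ has non-split square-zero extensions.
\end{abstract}

\maketitle

\section{Introduction}

The triplet vertex algebra $\triplet$ is the basic example of a $C_2$-cofinite but irrational vertex operator algebra \cite{AM}. Its fixed point subalgebras $\triplet^\Gamma$, for finite $\Gamma\subset PSL(2,\C)$, were studied by Adamovi\'c, Lin and Milas \cite{ALM} as logarithmic counterparts of the rational theories at $c=1$. Their conjecture that every $\triplet^\Gamma$ is $C_2$-cofinite is now a special case of a theorem of Riesen \cite{R}. Behind it lies the problem of classifying $C_2$-cofinite theories. The first question in such a classification is whether these algebras are isolated or can be deformed.

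Huang \cite{Hu1} showed that square-zero extensions of $V$ by a module $M$ are classified by a cohomology group $H^2(V,M)$, and first-order deformations by $H^2(V,V)$. These groups are hard to compute. Kovalchuk and Qi \cite{KQ} treated freely generated algebras. Linshaw and Qi \cite{LQ} proved $H^2(V,V)=0$ for affine algebras at positive integer level and for $L_{-4/3}(\mathfrak{sl}_2)$. Popov and Rastelli \cite{PR} proved it for Virasoro minimal models and for admissible $\mathfrak{sl}_2$. For rational algebras, vanishing is conjectured in \cite{Hu3,LQ}. In the logarithmic case $H^2(V,M)$ need not vanish, so one has to determine what it is.

We call $V$ \emph{strongly finite} if it is simple, self-contragredient, $C_2$-cofinite and of CFT type. Our main result is

\begin{theorem}\label{main}
Let $V$ be a strongly finite vertex operator algebra. For every $V$-module $M$ there is a natural isomorphism
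$$H^2(V,M)\cong\Ext^3_V(V,M).$$
In particular, the first-order deformations of $V$ are classified by the finite-dimensional space $\Ext^3_V(V,V)$.
\end{theorem}

For rational $V$ the right side is zero. Our concern is the irrational case, where the theorem replaces a problem about operator products by a computation in a finite abelian category. For the algebras of \cite{ALM} we get

\begin{theorem}\label{ade}
For $p\ge2$ and every finite $\Gamma\subset PSL(2,\C)$, all first-order and formal deformations of $\triplet^\Gamma$ are trivial. On the other hand, $\triplet$ has a simple module $M$ with $\dim H^2(\triplet,M)=4$.
\end{theorem}

Theorem \ref{main} is deduced in Section \ref{prelim} from the following statement.

\begin{theorem}\label{inj}
Let $V$ be strongly finite and let $I$ be an injective $V$-module. Then every square-zero extension of $V$ by $I$ splits, and every derivation $V\to I$ is inner.
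\end{theorem}

Here is the idea of the proof. An extension by $N$ defines a $1$-cocycle on a cylinder with two marked points, carrying a module $Q$ and its dual. When the points are close, the cocycle is obtained from the evaluation map. We move them apart and apply the coevaluation map (Section \ref{cyl}). The result is a derivation of the extension, whose restriction to $N$ is the monodromy of $N$ around $Q$ (Section \ref{der}). The vacuum module has no monodromy, so we apply this to the permutation orbifold of $V\otimes V$ (Section \ref{perm}). The finiteness theorem needed to pass to the limit is proved in the Appendix.

We finish with a few words about related ideas. Our complex is a version of the degree one chiral chain complex of Beilinson and Drinfeld \cite{BD}. Van Ekeren and Heluani \cite{vEH} made that complex explicit on elliptic curves, obtained cocycles from extensions of modules, and proved finiteness under additional hypotheses. The degree $3$ in Theorem \ref{main} is suggested by the deformation theory of $E_2$-algebras \cite{Fr}, which we do not use. We rely on McRae's recent theorem \cite{Mc3} on the existence of duals.

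\section{Extensions, derivations and Ext groups}\label{prelim}

We write $D$ for the translation operator of a vertex algebra. A \emph{module} for a vertex operator algebra is a grading-restricted generalized module, and $M_h$ is a generalized eigenspace of $L(0)$. Weights are compared by their real parts. We use the following known results.

\begin{itemize}
\item[(F1)] Let $V$ be $C_2$-cofinite and of CFT type. Finitely generated weak modules are modules, have finite length, and are $C_k$-cofinite for all $k$. The modules form a finite abelian braided tensor category, with tensor product $\boxtimes$ defined by logarithmic intertwining operators. Products of these operators converge, extend to multivalued solutions of differential equations with regular singularities, and are associative and commutative \cite{Mi1,Hu2,HLZ}.
\item[(F2)] If $V$ is strongly finite, this category is rigid \cite[Theorem 4.5]{Mc3}. Hence $\boxtimes$ is exact, projective and injective modules coincide, and $X\boxtimes Q$ is projective whenever $Q$ is.
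\item[(F3)] If $V$ is strongly finite and $G\subset{\rm Aut}(V)$ is finite, then $V^G$ is strongly finite (\cite{Mi2} for solvable $G$, \cite{R} in general). Restriction to $V^G$ has a left adjoint, which sends $X$ to the untwisted direct summand of $V\boxtimes X$ \cite{Mc1}. This adjoint is exact by (F2), so restriction preserves injectives.
\item[(F4)] In a weak module $M$, the kernel of $L(-1)$ is $\Hom_V(V,M)$ \cite{Li1}. Its elements, the \emph{vacuum-like} vectors, have weight $0$.
\end{itemize}

Only the summand of $M$ with integral weights contributes to either side of Theorem \ref{main}, so we assume that coefficient modules have integral weights. An \emph{extension} of $V$ by $M$ is a $\Z$-graded vertex algebra $B$ with a surjection onto $V$ whose kernel is the module $M$, such that products in $M$ vanish and $D|_M=L(-1)$. Their classes form $H^2(V,M)$, denoted $H^2_{1/2}(V,M)$ in \cite{Hu1}. The split extension is $V\ltimes M$.

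A \emph{derivation} is a linear map $\delta:V\to M$ such that $a\mapsto a+\delta a$ is a homomorphism into $V\ltimes M$. Let $\Der(V,M)$ be the space of derivations of degree $0$. The \emph{inner} derivations are
$$\ad_u(a)=\Res_z e^{-zL(-1)}Y(a,z)u=-u_0a,\qquad u\in M.$$
Note that $\ad_{L(-1)u}=0$.

\begin{lemma}\label{conf}
If $\delta\in\Der(V,M)$, then $\delta\omega\in L(-1)M$. Every extension $B$ contains a lift $\tilde\omega\in B_2$ of $\omega$ with $\tilde\omega_0=D$.
\end{lemma}
\begin{proof}
Let $\delta$ be a derivation of degree $k\in\{0,1\}$ and put $u=\delta\omega$. Applying $\delta$ to $\omega_0a=Da$ gives $u_0=0$. By skew-symmetry, $u_0\omega=0$ has the form $L(-1)\bigl((L(0)-1)u+L(-1)u'\bigr)=0$. By (F4) the vector in brackets is zero, so $u=L(-1)v$ for some $v$.

Let $k=1$ and let $L(0)_{nil}$ be the nilpotent part of $L(0)$. Applying $\delta$ to $\omega_1a=L(0)a$ gives $(1+L(0)_{nil})\delta=v_0$, so $\delta$ is inner. For any lift $\omega'\in B_2$, the operator $\omega'_0-D$ is such a derivation. We can therefore correct $\omega'$ by an element of $M_2$.
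\end{proof}

\begin{lemma}\label{middle}
If $I$ is injective, $u\in I_1$ and $\ad_u=0$, then $u\in L(-1)I_0$.
\end{lemma}
\begin{proof}
Put $\Delta(z)a=a-\sum_{n\ge1}\frac1n(-z)^{-n}u_na$. This is Li's operator \cite{Li2} for the vector $u$ of $V\ltimes I$. The fields $Y(\Delta(z)a,z)$ make $V\oplus I$ a $V$-module, which is an extension of $V$ by $I$. In this module $L(-1)\one$ is congruent to $u_1\omega$, hence to $L(0)u$, modulo $L(-1)I$. The extension splits, so $\one+m$ is vacuum-like for some $m\in I$. Thus $L(0)u\in L(-1)I$, and the claim follows.
\end{proof}

\begin{proposition}
Theorem \ref{inj} implies Theorem \ref{main}.
\end{proposition}
\begin{proof}
By Theorem \ref{inj}, Lemma \ref{middle} and (F4), for injective $I$ we have a natural exact sequence
$$0\to\Hom_V(V,I)\to I_0\xrightarrow{L(-1)}I_1\xrightarrow{\ad}\Der(V,I)\to0 .$$
Let $M\to I^\bullet$ be an injective resolution. The complexes $I^\bullet_0$ and $I^\bullet_1$ are exact in positive degrees, so $H^1(\Der(V,I^\bullet))\cong\Ext^3_V(V,M)$. Pulling back $V\ltimes I^0\to V\ltimes(I^0/M)$ along derivations gives an exact sequence
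$$\Der(V,I^0)\to\Der(V,I^0/M)\to H^2(V,M)\to H^2(V,I^0).$$
The last term is zero, so $H^2(V,M)\cong H^1(\Der(V,I^\bullet))$.
\end{proof}

\section{A cocycle on the cylinder}\label{cyl}

Call a vector \emph{singular} if it is killed by all modes that lower the weight. In this section and the next we fix:
\begin{itemize}
\item a strongly finite vertex operator algebra $W$, and the universal $W$-module $P$ generated by a singular vector $\mathbf p$;
\item a direct summand $Q$ of $P$, its contragredient $Q'$, and the component $\mathbf q\in Q$ of $\mathbf p$;
\item a module $N$ without nonzero vacuum-like vectors, and an extension $B$ of $W$ by $N$;
\item an intertwining operator $\Y$ of type $\binom{X}{N\,Q}$, and a singular vector $x'\in X'$.
\end{itemize}
Define $\nu:N\to Q^*$ by
\begin{equation}\label{nu}
\nu(n)(t)=\frac1{2\pi i}\bigl\langle x',\Y(n,e^{\pi i})t-\Y(n,e^{-\pi i})t\bigr\rangle .
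\end{equation}

\begin{theorem}\label{key}
There are a weak $W$-module $Q\sm\subset Q^*$ and a derivation $\mathfrak d:B\to Q\sm$ with $\mathfrak d|_N=-\nu$. If $B=W\ltimes N$, then $\nu\circ\delta$ is inner for every $\delta\in\Der(W,N)$.
\end{theorem}

The proof ends in Section \ref{der}.

\subsection{The complex}
Let $R$ be the local ring of $\C[s]$ at $s=0$. Let $\cO$ be the ideal of functions vanishing at $z=0$ and $z=\infty$ in $R[\frac1{z-1},\frac s{z-s}]$. It has the $R$-basis
$$g=\frac z{(z-1)(z-s)},\qquad \frac z{(z-1)^k},\qquad\frac{s^{k-1}z}{(z-s)^k}\qquad(k\ge2).$$
For homogeneous $a$ put
$$a[f]=\Res_{z=1}f(z)z^{\wt a-1}Y(a,z-1),\qquad a\langle f\rangle=a[f(z)]\otimes1+1\otimes a[f(sz)].$$
The second operator acts on a tensor product of two modules, which we think of as placed at $1$ and $s$. Let
$$C(B)=B\otimes\cO\otimes Q\otimes Q',\qquad d(a\otimes f\otimes c)=a\langle f\rangle c\in Q\otimes Q'\otimes R,\qquad Z(B)=\ker d .$$
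Here $B$ acts through $W$. Put $\kappa(z,w)=\frac z{z-w}-\frac z{z-1}$. Let $\Rel(B)$ be the $R$-span of the chains
\begin{gather}
\one\otimes f\otimes c,\qquad (Da+(\wt a)a)\otimes f\otimes c+a\otimes zf'\otimes c,\label{rel1}\\
\sum_i a_i\otimes h_i\otimes c-a\otimes b\langle\Phi(z,\cdot)\rangle c+b\otimes a\langle\Phi(\cdot,w)\rangle c.\label{rel2}
\end{gather}
In \eqref{rel2}, $\Phi$ is $f(z)h(w)$ or $\kappa(z,w)h(w)$ with $f,h\in\cO$, and the homogeneous vectors $a_i$ and functions $h_i$ are defined by
$$\Res_{z=w}\Phi(z,w)z^{\wt a-1}w^{\wt b-1}Y(a,z-w)b=\sum_iw^{\wt a_i-1}h_i(w)a_i .$$
One checks directly that the $h_i$, and the Laurent coefficients of $\Phi$ in either variable at the two marked points, lie in $\cO$. The Jacobi identity gives $\Rel(B)\subset Z(B)$. We define $C(W)$, $Z(W)$ and $\Rel(W)$ in the same way. The kernel $C^N$ of $C(B)\to C(W)$ lies in $Z(B)$.

\begin{proposition}\label{fg}
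The $R$-modules $Z(W)/\Rel(W)$ and ${\rm coker}\,d$ are finitely generated.
\end{proposition}
\begin{proof}
Let $f$ be a basis function with pole order $k$, where $k=1$ for $g$. Give $a\otimes f\otimes t\otimes t'$ the degree $\wt a+k-1+\wt t+\wt t'$. The chains of bounded degree form a finitely generated module. For $k\ge2$, the leading term of $a\langle f\rangle$ is $a_{-k}\otimes1$ or $1\otimes a_{-k}$. The claim about the cokernel now follows from $C_2$-cofiniteness.

Consider the chains involving $g$. By \eqref{rel1}, and by \eqref{rel2} with $\Phi=\kappa(z,w)g(w)$, we can rewrite them without raising the degree, so that $g$ occurs only with one of finitely many strong generators $a$. By \eqref{rel2} with $\Phi=g(z)h(w)$, if $c\in C_2(Q)\otimes Q'+Q\otimes C_2(Q')$ then $a\otimes g\otimes c$ is congruent to chains with $k\ge2$ and chains of lower degree. So, modulo $\Rel(W)$, the leading term of a chain of large degree involves only $k\ge2$.

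Let $\Omega(Q)\to Q$ be the complex defined in the Appendix. Its defining relations are the leading terms of \eqref{rel1} and \eqref{rel2}, taken with basis functions that have their pole at $1$. The same holds for $\Omega(Q')$ at the point $s$, if we use $\kappa+(1-s)g(z)=\frac z{z-w}-\frac z{z-s}$ in place of $\kappa$. When $f$ and $h$ have poles at different points, the leading terms of \eqref{rel2} are the boundaries in the tensor product of these two complexes.

By Theorem \ref{app} and the K\"unneth formula, this tensor product has finite-dimensional first homology. Hence every cycle of large degree is congruent modulo $\Rel(W)$ to a cycle of smaller degree.
\end{proof}

\subsection{A contour integral}
By (F2) there are maps ${\rm ev}:Q\boxtimes Q'\to W$ and ${\rm coev}:W\to Q'\boxtimes Q$ which satisfy the duality identities. Let $\Y_{\rm ev}$ be the intertwining operator of ${\rm ev}$, and let $\Y_2$ be the canonical one of type $\binom{Q'\boxtimes Q}{Q'\ Q}$. Associativity and duality give an operator $\Y_1$ with
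\begin{equation}\label{zigzag}
\Y_1(t,1)\Y_2(t',s)=Y_Q(\Y_{\rm ev}(t,1-s)t',s),\qquad \Y_1(t,1)\,{\rm coev}(\one)=e^{L(-1)}t .
\end{equation}
For $0<s<1<z$ put
$$G_s(n,z;t\otimes t')=\frac1{2\pi i}\langle x',\Y(n,z)\Y_1(t,1)s^{L(0)}\Y_2(t',1)\mathbf q\rangle .$$
Let $\gamma_s$ be the positively oriented boundary of the region $s/2\le|z|\le2$, $|\arg z|\le\pi/2$. It surrounds $s$ and $1$. By the first identity in \eqref{zigzag}, the continuation of $G_s$ along $\gamma_s$ is single-valued for $s$ near $1$, hence for all $s\in(0,1)$. Define an $R$-linear map from $C^N$ to meromorphic functions on $(0,1)$ by
$$\xi^{\rm an}(n\otimes f\otimes c)=\oint_{\gamma_s}f(z)z^{\wt n-1}G_s(n,z;c)\,dz .$$
A derivation $\delta\in\Der(W,N)$ induces a map $\delta:C(W)\to C^N$.

\begin{lemma}\label{one}
The map $\xi^{\rm an}$ vanishes on $C^N\cap\Rel(B)$. For $\delta\in\Der(W,N)$ it vanishes on $\delta Z(W)$.
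\end{lemma}
\begin{proof}
It is enough to show that the expansions at $s=1$ vanish. Put
$$\mathsf w(t\otimes t')=e^{(s-1)L(-1)}\Y_{\rm ev}(t,1-s)s^{L(0)}t'.$$
This is a series in powers of $1-s$ and $\log(1-s)$ with coefficients in $W$. The Jacobi identity for $\Y_{\rm ev}$ gives $\mathsf w(a\langle f\rangle c)=a[f]\mathsf w(c)$, where on the right $f$ is expanded in powers of $s-1$. The coefficients of this expansion have poles only at $1$ and vanish at $0$ and $\infty$. Since $x'$ and $\mathbf q$ are singular, the functional $\Psi(n)=\langle x',\Y(n,1)s^{L(0)}\mathbf q\rangle$ vanishes on $a[f]N$ for all such functions.

Choose a graded linear section $\rho:W\to B$, extend $\Psi$ by zero on $\rho(W)$, and set
$$\eta(a\otimes f\otimes c)=\Psi\bigl(a[f]\rho\mathsf w(c)\bigr).$$
We have $b[h]\rho(w)-\rho(b[h]w)\in N$ for $w\in W$. So the Jacobi identity in $B$ shows that $\eta$ vanishes on $\Rel(B)$. By \eqref{zigzag} and associativity, $\eta|_{C^N}$ is the convergent expansion of $\xi^{\rm an}$ at $s=1$. This proves the first claim.

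For the second, $\Psi((\delta a)[f]\mathsf w(c))=\Psi(\delta(a[f]\mathsf w(c)))$. Hence the expansion of $\xi^{\rm an}\delta$ is $\Psi\delta\mathsf wd$, which vanishes on cycles.
\end{proof}

Next we let $s\to0$. Let $\cR_m\subset\cO$, $m\ge1$, be the space of rational functions over $\C$ with poles only at $1$ which vanish to order at least $m$ at $0$ and $\infty$. Let $\gamma$ be the limit of the contours $\gamma_s$. It starts at $0$, goes around $1$, and returns to $0$. Put
$$G(n,z;t)=\frac1{2\pi i}\langle x',\Y(n,z-1)t\rangle,$$
where $\arg(z-1)$ runs from $-\pi$ to $\pi$ along $\gamma$.

\begin{lemma}\label{zero}
Near $s=0$, every value of $\xi^{\rm an}$ is a convergent series in terms $s^h(\log s)^j$, where $h$ is bounded below independently of the chain. Let $\xi^N:C^N\to\C((s))$ be the part with $h\in\Z$ and $j=0$. If $m$ is large, $f\in\cR_m$, and $\Y_2(t',1)\mathbf q-{\rm coev}(\one)$ has only components of positive weight, then the constant term of $\xi^N(n\otimes f\otimes t\otimes t')$ is
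$$\int_\gamma f(z)z^{\wt n-1}G(n,z;t)\,dz .$$
The bound on $m$ does not depend on $n$, $t$ or $t'$.
\end{lemma}
\begin{proof}
Cut $\gamma_s$ at $|z|=2s$ and $|z|=1/2$. Let $h_1$ and $h_2$ run over the weights of $N\boxtimes Q'\boxtimes Q$ and $Q'\boxtimes Q$, respectively. We use (F1) on each piece.

On the outer piece, $G_s$ is a series in $s^{h_2}$. On the inner piece, $z^{\wt n}G_s$ is a series in $s^{h_1}$ whose coefficients are functions of $z/s$. On each of the two middle segments, $G_s$ is a product of intertwining operators in the order $t,n,t'$, so $z^{\wt n}G_s$ is a series in $z^{h_1}(s/z)^{h_2}$. Logarithms are allowed in all three cases, and the convergence is uniform for small $s$. On the middle segments $f$ is a power series in $z$ and $s/z$. Termwise integration against $dz/z$ produces only exponents in $h_1+\Z_{\ge0}$ and $h_2+\Z_{\ge0}$. This proves the first claim.

If $f\in\cR_m$, the inner piece and the endpoints $|z|=2s$ contribute only exponents in $m+h_1+\Z_{\ge0}$. For large $m$, the constant term is therefore the integral over $\gamma$ of the term $h_2=0$. By \eqref{zigzag} this term is $\frac1{2\pi i}\langle x',\Y(n,z)e^{L(-1)}t\rangle$. It equals $G(n,z;t)$ because $L(1)x'=0$.
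\end{proof}

Call an $R$-linear map into $\C((s))$ \emph{bounded} if its image lies in $s^{-c_0}\C[[s]]$ for some $c_0$. Thus $\xi^N$ is bounded.

\begin{proposition}\label{bounded}
There is a bounded map $\xi$ on $C(B)$ which vanishes on $\Rel(B)$ and extends $\xi^N$. For $\delta\in\Der(W,N)$ there is a bounded map $\tau$ on $Q\otimes Q'\otimes R$ with $\xi^N\delta=\tau d$.
\end{proposition}
\begin{proof}
The $R$-module $\C((s))$ is injective. So Lemma \ref{one} gives an extension $\xi$ of $\xi^N$ which vanishes on $\Rel(B)$. By Proposition \ref{fg}, $Z(B)/(\Rel(B)+C^N)$ is finitely generated, so $\xi$ is bounded on $Z(B)$. The image of $d$ is a submodule of a free $R$-module, hence free. Thus $Z(B)$ has a complement in $C(B)$, and we redefine $\xi$ to be zero there.

By Lemma \ref{one}, $\xi^N\delta$ defines a bounded map on the image of $d$. Since ${\rm coker}\,d$ is finitely generated, this map has a bounded extension.
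\end{proof}

\section{From the cocycle to a derivation}\label{der}

\subsection{Smooth functionals}
Let $F$ be a $\Z$-graded vertex algebra and $M$ a weak $F$-module. Define
$$M\sm=\{\alpha\in M^*:\ \text{for some $m$, }\alpha(a[f]M)=0\text{ for all }a\in F,\ f\in\cR_m\}.$$
For $\alpha\in M\sm$, the series $\alpha(Y(a,z-1)v)$ is the expansion at $z=1$ of a rational function with poles only at $0,1,\infty$. Let $(Y(a,z)\alpha)(v)$ be its expansion at $z=0$.

This makes $M\sm$ a weak $F$-module. It is one half of Li's regular representation \cite{Li3}. Indeed, the commutator formula shows that $M\sm$ is preserved, and the Jacobi identity follows by re-expanding the rational functions $\alpha(Y(a,z-1)Y(b,w-1)v)$.

Write $a\{f\}=\Res_{z=1}f(z)Y(a,z-1)$. For $k\ge0$, let $f_k$ have poles only at $1$, agree with $z^k$ to sufficiently high order at $0$, and vanish to sufficiently high order at $\infty$. The residue theorem gives
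\begin{equation}\label{action}
a_k\alpha=-\alpha\circ a\{f_k\}.
\end{equation}

Let $O_m\subset Q'$ be the span of the vectors $a[h]t'$, where $a\in W$, $t'\in Q'$, and $h$ has poles only at $1$, vanishes at $0$, and vanishes to order at least $m$ at $\infty$. It has finite codimension by (F1). Let $\Pi(t')=\Y_\boxtimes(t',1)\mathbf p\in\overline{Q'\boxtimes P}$, where $\Y_\boxtimes$ is the canonical intertwining operator.

\begin{lemma}\label{dense}
The composite of $\Pi$ with the projection onto any finite sum of weight spaces is surjective. For each $m$ there is $h_0$ such that $t'\in O_m$ whenever $\Pi(t')$ has no component of weight at most $h_0$.
\end{lemma}
\begin{proof}
Since $\mathbf p$ generates $P$, the Jacobi identity shows that $\Pi^*:(Q'\boxtimes P)'\to(Q')^*$ is injective. This gives the first claim.

A functional $\alpha$ which vanishes on $O_m$ is a singular vector of $(Q')\sm$. So it defines a homomorphism $P\to(Q')\sm$. The resulting functional on $Q'\otimes P$ satisfies the $P(1)$-compatibility condition \cite{Li3}, and by (F1) it belongs to $(Q'\boxtimes P)'$. Thus the finite-dimensional space $(Q'/O_m)^*$ lies in the image of $\Pi^*$. This gives the second claim.
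\end{proof}

\subsection{Free covers}
Let $\mathfrak g$ be the Lie algebra of modes of the Lie conformal algebra $B$. Let $F$ be the universal enveloping vertex algebra of $B$, with $\one\in B$ identified with the vacuum. We have a surjection $\pi:F\to B$. Put $J=\pi^{-1}(N)$. The vector $\tilde\omega$ of Lemma \ref{conf} satisfies $\tilde\omega_0=D$ on $F$, and we write $L(-1)=\tilde\omega_0$ on $F$-modules.

Let $\mathfrak p\subset\mathfrak g$ be spanned by the modes that lower the weight by at least a fixed large integer. We may assume that $\mathfrak p$ kills finite-dimensional generating subspaces of $Q$ and $Q'$, and contains only modes $a_n$ with $n\ge0$. Inducing these subspaces from $\mathfrak p\oplus\C\one_{-1}$ gives $F$-modules and surjections
$$M\to Q,\qquad M'\to Q',$$
with kernels $K$ and $K'$. (Here $M'$ is not a contragredient.) We denote the surjections by a bar. Note that $JM\subset K$.

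\begin{lemma}\label{theta}
There is a bounded map $\theta=\sum_i\theta_is^i$ on $M\otimes M'\otimes R$ such that
\begin{equation}\label{thetaeq}
\theta(a\langle f\rangle c)=\xi(\pi(a)\otimes f\otimes\bar c)\qquad(a\in F,\ f\in\cO,\ c\in M\otimes M').
\end{equation}
\end{lemma}
\begin{proof}
Since $N$ has no vacuum-like vectors, $D$ is injective on $B/\C\one$. So $B/\C\one$ is a free $\C[D]$-module. Let $\mathfrak o$ be the quotient of $B\otimes\cO$ by the relations \eqref{rel1}. It is a Lie algebra over $R$, acting by the operators $a\langle f\rangle$.

The polar parts of the basis of $\cO$ are triangular with unit leading coefficients. Hence $\mathfrak o$ meets $\mathfrak p\oplus\mathfrak p$ trivially, and their sum has a free complement in the algebra of modes at the two points. By the PBW theorem, $M\otimes M'\otimes R$ is a free $U(\mathfrak o)$-module.

The relations \eqref{rel2} with $\Phi=f(z)h(w)$ say that $\xi$ defines a $1$-cocycle of $\mathfrak o$ on this module. By freeness, the cocycle factors through the direct summand $\mathfrak o\cdot(M\otimes M'\otimes R)$. Extension by zero gives a bounded $\theta$ which satisfies \eqref{thetaeq} for $a\in B$.

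The relation \eqref{rel2} with $\Phi=\kappa(z,w)h(w)$ expresses $(a_{-1}b)\otimes h\otimes c$ through chains whose fields are $a$, $b$ and $a_ib$, $i\ge0$. It holds for both sides of \eqref{thetaeq}. Induction on the PBW length now gives \eqref{thetaeq} for all $a\in F$.
\end{proof}

Thus $\theta$ is invariant on $K\otimes M'$ and on $M\otimes K'$. For $f\in\cR_m$ we have $f(sz)=O(s^m)$. Since $\theta$ is bounded, it follows that
\begin{equation}\label{smooth}
\theta_i(\cdot\otimes v')|_K\in K\sm\quad(v'\in M'),\qquad\theta_i(\cdot\otimes k')\in M\sm\quad(k'\in K').
\end{equation}
In the same way we can fix $m_0$ such that
\begin{equation}\label{small}
\theta_1(K\otimes a[h]M')=0
\end{equation}
for all $a\in F$ and all $h$ as in the definition of $O_{m_0}$. To see this, use invariance under $a\langle h(z/s)\rangle$.

Let $h_0\ge0$ correspond to $m_0$ in Lemma \ref{dense}. Choose $t'_0\in Q'$ such that $\Pi(t'_0)$ agrees in weights at most $h_0$ with ${\rm coev}(\one)\in Q'\boxtimes Q\subset Q'\boxtimes P$. Lift it to $v_0'\in M'$ and set
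$$e=\theta_0(\cdot\otimes v'_0)|_K\in K\sm .$$
By \eqref{thetaeq} and Lemma \ref{zero}, there is an $m$ such that
\begin{equation}\label{eJ}
e(j\{f\}v)=\int_\gamma f(z)G(\pi j,z;\bar v)\,dz\qquad(j\in J,\ v\in M,\ z^{1-\wt j}f\in\cR_m).
\end{equation}

\begin{lemma}\label{beta}
There is $\beta\in M\sm$ with $\beta|_K=L(-1)e$.
\end{lemma}
\begin{proof}
Take $\varphi=f_0$ as in \eqref{action}, with a large order $l$ at both ends. Put $\chi(z)=z^{-1}\varphi(1/z)$. It vanishes at $0$ and equals $z^{-1}+O(z^{-l})$ at $\infty$. By the Jacobi identity, $\Pi(\omega[\chi]t_0')$ is obtained from $\Pi(t'_0)$ by applying $L(-1)$ plus a series in $L(-n)$, $n\ge l$. Since $L(-1){\rm coev}(\one)=0$, it has no component of weight at most $h_0$. Hence $\omega[\chi]t'_0\in O_{m_0}$. So $\tilde\omega[\chi]v_0'$ is the sum of some $k'\in K'$ and of vectors $a[h]v'$ as in \eqref{small}.

For $f=\varphi(z)\chi(z/s)\in\cO$ we have
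$$\tilde\omega\langle f\rangle=s\,\tilde\omega\{\varphi\}\otimes1+1\otimes\tilde\omega[\chi]+O(s^l).$$
Apply $\theta$ to $\tilde\omega\langle f\rangle(k\otimes v'_0)$, $k\in K$, and take the coefficient of $s$. By \eqref{action} and \eqref{small},
$$(L(-1)e)(k)=\theta_1(k\otimes\tilde\omega[\chi]v'_0)=\theta_1(k\otimes k').$$
By \eqref{smooth} we may take $\beta=\theta_1(\cdot\otimes k')$.
\end{proof}

\subsection{The derivation}
The kernel of the restriction map $M\sm\to K\sm$ is the weak $W$-module $Q\sm$. Since $\ad_{L(-1)e}=0$, the inner derivation $\ad_\beta:F\to M\sm$ takes its values in $Q\sm$.

\begin{lemma}\label{eval}
For $j\in J$ we have $\ad_\beta(j)=-\nu(\pi j)$.
\end{lemma}
\begin{proof}
Let $f$ have poles only at $1$ and vanish to high order at $\infty$. Define $U(j,f)\in M^*$ by
$$U(j,f)(v)=\int_\gamma f(z)G(\pi j,z;\bar v)\,dz-e(j\{f\}v).$$
The integral converges because both branches of $G$ are regular at $z=0$. By \eqref{eJ}, $U(j,f)=0$ if $f$ also vanishes to high order at $0$. Integration by parts and \eqref{nu} give
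\begin{equation}\label{parts}
U(Dj,f)+U(j,f')=f(0)\,\nu(\pi j).
\end{equation}

Let $b\in F$, and let $h$ have poles only at $1$, with $z^{1-\wt b}h$ vanishing at $\infty$. Since $x'$ is singular, the Jacobi identity for $\Y$ gives
$$G(n,z;b\{h\}t)=-\sum_{i\ge0}\frac{h^{(i)}(z)}{i!}G(b_in,z;t).$$
Together with the commutator formula, this yields
\begin{equation}\label{ward}
U(j,f)(b\{h\}v)=-\sum_{i\ge0}U\bigl(b_ij,fh^{(i)}/i!\bigr)(v)-e(b\{h\}j\{f\}v).
\end{equation}
If $\wt b<0$, then $b$ acts as zero on $Q$ and $N$. The integrals are then absent, and $h$ may also have a pole at $0$.

Taking $z^{1-\wt b}h\in\cR_{m'}$ in \eqref{ward}, with $m'$ large, shows that $U(j,f)\in M\sm$. Put $U_k=U(j,f_k)$, which is zero for large $k$. Now take $b=\tilde\omega$ and $h=f_0$ in \eqref{ward}. The terms with $i\ge1$ vanish. Since $j\{f_k\}v\in K$, Lemma \ref{beta} and \eqref{action} give
$$L(-1)U_k=U(Dj,f_k)+j_k\beta .$$
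By \eqref{parts}, $j_k\beta=L(-1)U_k+kU_{k-1}-\delta_{k,0}\nu(\pi j)$. Hence the sum $\ad_\beta(j)=\sum_{k\ge0}(-L(-1))^kj_k\beta/k!$ telescopes to $-\nu(\pi j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Lemma \ref{eval}, $\ad_\beta$ vanishes on $\ker\pi$. It therefore induces a derivation $\mathfrak d:B\to Q\sm$ with $\mathfrak d|_N=-\nu$.

Let $B=W\ltimes N$ and $\delta\in\Der(W,N)$. The automorphism $\phi=1+\delta$ of $B$ acts on $F$, $M$ and $M'$, and induces the identity on $Q$ and $Q'$. By Lemma \ref{conf}, it commutes with $L(-1)$. By Proposition \ref{bounded}, $\xi\phi-\xi=\tau d$. So \eqref{thetaeq} shows that $\theta\phi-\theta-\tau$ is a bounded invariant map on all of $M\otimes M'\otimes R$.

As in \eqref{smooth}, the coefficients of this map, with the second argument fixed, lie in $M\sm$. Also $\tau$ vanishes on $K\otimes M'$, and $\phi v_0'-v_0'\in K'$. It follows that $e\phi-e=\beta'|_K$ for some $\beta'\in M\sm$. Then
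$$u=\beta\phi-\beta-L(-1)\beta'$$
vanishes on $K$, so $u\in Q\sm$. Since $\ad_{\beta\phi}=\ad_\beta\circ\phi$, we get $-\nu\circ\delta=\mathfrak d\phi-\mathfrak d=\ad_u$.
\end{proof}

\section{The permutation orbifold and the proof of Theorem \ref{inj}}\label{perm}

We may assume $V\ne\C$. Let $\sigma$ be the flip of $\mathbb V=V\otimes V$, and write $\mathbb V=W\oplus W^-$ with $W=\mathbb V^\sigma$. By (F3), $W$ is strongly finite. The module $W^-$ is a simple current with $W^-\boxtimes W^-\cong W$ \cite{CM}.

The monodromy of $W^-$ with an indecomposable module is therefore $\pm1$. Call the module \emph{odd} if it is $-1$. Composition factors of odd modules are odd. Odd modules exist, because $\mathbb V$ has nonzero $\sigma$-twisted modules \cite{BDM}.

Choose a simple odd module with the smallest possible lowest weight, and let $Q$ be its projective cover. Then $Q$ is odd, so it is generated by a vector of lowest weight. Hence it is a quotient of $P$. Being projective, it is a direct summand of $P$.

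\begin{proposition}\label{orb}
Let $N$ be an injective $W$-module such that every simple submodule $S$ satisfies $S\cong W^-$ or $S\cong W^-\boxtimes S$. Then $H^2(W,N)=0$, and every derivation in $\Der(W,N)$ is inner.
\end{proposition}
\begin{proof}
We may assume that $N$ has a simple socle $S$. Since $S\not\cong W$, the module $N$ has no nonzero vacuum-like vectors.

The monodromy $\mu$ of $S\boxtimes Q$ has an eigenvalue $\lambda\ne1$. If $S\cong W^-$, then $\mu=-1$. If $S\cong W^-\boxtimes S$, the hexagon identity shows that the spectrum of $\mu$ is stable under multiplication by $-1$.

Let $X$ be a simple quotient of ${\rm coker}(\mu-\lambda)$. By (F2), $S\boxtimes Q$ is an injective submodule of $N\boxtimes Q$. So the map $S\boxtimes Q\to X$ extends to $N\boxtimes Q$. Let $\Y$ be the corresponding intertwining operator, and let $x'\ne0$ be a vector of lowest weight in $X'$. For $n\in S$ we have
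$$2\pi i\,\nu(n)(t)=(\lambda-1)\langle x',\Y(n,e^{-\pi i})t\rangle .$$
This is not identically zero, because $x'$ generates $X'$.

Now let $B$ be an extension of $W$ by $N$, and apply Theorem \ref{key}. The map $\nu=-\mathfrak d|_N$ is a homomorphism of modules which is nonzero on $S$. So it is injective. The image of $\mathfrak d$ lies in a finitely generated submodule of $Q\sm$, since $B$ is finitely generated. On any such submodule containing $\nu(N)$, the map $\nu$ has a left inverse $r$, because $N$ is injective.

The degree zero component of $-r\mathfrak d$ is a derivation $B\to N$ which is the identity on $N$. Its kernel splits $B$. Finally, for $\delta\in\Der(W,N)$, the derivation $\delta=r\nu\delta$ is inner by Theorem \ref{key}.
\end{proof}

\begin{lemma}\label{descent}
Let $M$ be an injective $\mathbb V$-module. An extension of $\mathbb V$ by $M$ splits if its restriction to $W$ splits. A derivation in $\Der(\mathbb V,M)$ is inner if its restriction to $W$ is inner.
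\end{lemma}
\begin{proof}
A section over $W$ makes the extension $B$ a $W$-module. On $B$ we have $D=L(-1)$. Indeed, the difference induces a $W$-homomorphism $W^-\to M$ of degree one, which must be zero. By (F3), $M$ is injective over $W$. So $W^-$ lifts to a $W$-submodule of $B$.

The $M$-component of the product of two lifted vectors is an intertwining operator. It therefore corresponds to a homomorphism $W^-\boxtimes W^-=W\to M$, that is, to a vacuum-like vector $m_0$. Replace the lift of each $w\in W^-$ by $w-\frac12w_{-1}m_0$. This removes the $M$-component and splits $B$.

For the second claim, we may assume that $\delta|_W=0$. Then $\delta|_{W^-}$ is a $W$-homomorphism. By the adjunction in (F3), it has the form $w\mapsto w_{-1}m_0$ with $m_0$ vacuum-like. Thus $0=\delta(w_nw')=2(w_nw')_{-1}m_0$ for all $w,w'\in W^-$. Hence $m_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
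Let $I$ be the injective hull of a simple module $S$, and let $E$ be the injective hull of $V$. The $\mathbb V$-module $M=I\otimes E$ is injective, with socle $S\otimes V$ \cite{Mc2}. By (F3) it is injective over $W$.

Let $\psi$ be a class in $H^2(V,I)$, or an element of $\Der(V,I)$ modulo inner derivations. Tensoring with $V$ and using $I\otimes V\subset M$ gives a class $\psi_1$ for $\mathbb V$ with values in $M$.

Let $S_0$ be a simple $W$-submodule of $M$. It generates a $\mathbb V$-submodule, which is a quotient of $S_0\oplus(W^-\boxtimes S_0)$ and contains $S\otimes V$. So $S_0$ or $W^-\boxtimes S_0$ occurs in $S\otimes V$.

Suppose first that $S\not\cong V$. Then $S\otimes V$ is not $\sigma$-stable. So it is simple over $W$ \cite{DM}, and it is isomorphic to its product with $W^-$. Proposition \ref{orb} applies to $M$, and Lemma \ref{descent} gives $\psi_1=0$.

Suppose next that $S=V$, so that $I=E$. Let $\psi_2$ be the class obtained from the second tensor factor. Write $M=M^+\oplus M^-$ for the eigenspaces of the flip. The flip changes the sign of $\psi_1-\psi_2$, so the restriction of this class to $W$ has its values in $M^-$. The vacuum-like vectors of $M$ are the multiples of $\one\otimes\one\in M^+$. Hence every simple submodule of $M^-$ is isomorphic to $W^-$. Proposition \ref{orb} and Lemma \ref{descent} give $\psi_1-\psi_2=0$.

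It remains to recover $\psi$. By (F4), $E/V$ has no nonzero vacuum-like vector of weight $-1$, so $\one\notin L(-1)E$. Choose a functional $\ell$ on $E$, supported in weight $0$, with $\ell(\one)=1$ and $\ell L(-1)=0$. The map $1\otimes\ell:M\to I$ commutes with the action of $V\otimes\one$ and with translation. It takes inner derivations to inner derivations. Restriction to $V\otimes\one$, followed by $1\otimes\ell$, sends $\psi_1$ to $\psi$ and $\psi_2$ to $0$. Hence $\psi=0$ in both cases.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{The $ADE$ subalgebras of $\triplet$}

\begin{corollary}\label{fixed}
Let $V$ be strongly finite and let $G\subset{\rm Aut}(V)$ be finite. Then $H^2(V^G,M)\cong H^2(V,M)$ for every $V$-module $M$. In particular, $H^2(V^G,V^G)$ is isomorphic to a direct summand of $H^2(V,V)$.
\end{corollary}
\begin{proof}
By (F3), an injective resolution of $M$ remains injective over $V^G$. By (F4), the functors $\Hom_V(V,\cdot)$ and $\Hom_{V^G}(V^G,\cdot)$ are both the kernel of $L(-1)$. So the two $\Ext^3$ groups agree, and Theorem \ref{main} applies to both algebras. Finally, $V^G$ is a direct summand of $V$.
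\end{proof}

\begin{proof}[Proof of Theorem \ref{ade}]
The algebra $\triplet$ is strongly finite \cite{AM}. Its module category is equivalent, as an abelian category, to that of the restricted quantum group $\overline U_q(\mathfrak{sl}_2)$, $q=e^{\pi i/p}$ \cite{NT}. The block of the vacuum module has two simple objects, $X^+=\triplet$ and $X^-$. By \cite{FGST},
$$\dim\Ext^n(X^+,X^+)=\begin{cases}n+1,&n\text{ even},\\0,&n\text{ odd},\end{cases}\qquad
\dim\Ext^n(X^+,X^-)=\begin{cases}0,&n\text{ even},\\n+1,&n\text{ odd}.\end{cases}$$
Theorem \ref{main} gives $H^2(\triplet,\triplet)=0$ and $\dim H^2(\triplet,X^-)=4$. By Corollary \ref{fixed}, $H^2(\triplet^\Gamma,\triplet^\Gamma)=0$.

A graded formal deformation which is trivial modulo $\varepsilon^n$ defines a class in this group modulo $\varepsilon^{n+1}$. So it can be trivialized order by order.
\end{proof}

\begin{remark}
We do not know a strongly finite $V$ with $\Ext^3_V(V,V)\ne0$. By Theorem \ref{main}, the existence of a deformable logarithmic vertex operator algebra of this kind is now a question about module categories alone.
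\end{remark}

\section{Appendix: A finiteness theorem}

Let $W$ be $C_2$-cofinite and of CFT type, and let $M$ be a $W$-module. Let $\Omega(M)=\Omega(W,M)$ be spanned by symbols $a_{[n]}\otimes v$, $n\le-2$, bilinear in $a\in W$ and $v\in M$. We impose $\one_{[n]}=0$, $(Da)_{[n]}=-na_{[n-1]}$, and
\begin{align}
\sum_{i\ge0}\binom mi(a_ib)_{[m+n-i]}\otimes v&=a_{[m]}\otimes b_nv-b_{[n]}\otimes a_mv&&(m,n\le-2),\label{A1}\\
\sum_{i\ge0}(-1)^i(a_{i-1}b)_{[n-1-i]}\otimes v&=\sum_{i\ge0}\bigl(a_{[-2-i]}\otimes b_{n+i}v+b_{[n-1-i]}\otimes a_{i-1}v\bigr)&&(n\le-1).\label{A2}
\end{align}
The map $d(a_{[n]}\otimes v)=a_nv$ is well defined, with cokernel $M/C_2(M)$.

\begin{theorem}\label{app}
The kernel of $d:\Omega(M)\to M$ is finite-dimensional.
\end{theorem}

\subsection{A presentation}
We may assume that the weights of $M$ lie in $h+\Z_{\ge0}$. Choose homogeneous strong generators $x^i$ of $W$, including $\omega$. Choose finitely many homogeneous vectors $m^\alpha$ which generate $M$ under negative modes. Put $\deg x^i=\wt x^i$ and $\deg m^\alpha=\wt m^\alpha-h$. Define the degree of a monomial in negative modes by adding the degrees of its factors.

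Choose $l$ such that $(x^i_{-1})^l\one\in C_2(W)$ for all $i$. By comparing weights, we see that the left sides below are combinations of monomials of smaller degree. Homogenizing with a parameter $\hbar$ of degree $1$ gives relations
\begin{equation}\label{pres}
x^i_nx^j=\hbar P^{ij}_n,\qquad(x^i_{-1})^l\one=\hbar P^i,\qquad x^i_nm^\alpha=\hbar P^{i\alpha}_n\qquad(n\ge0).
\end{equation}

Consider the vertex algebra over $\C[\hbar]$ presented by the first two families. It is a quotient of a free vertex algebra in the sense of \cite{Ro}. It is commutative modulo $\hbar$, so it is spanned by monomials. At $\hbar=1$ it is a $C_2$-cofinite vertex operator algebra of CFT type. By (F1), finitely many further relations give $W$. The same argument applies to $M$. We homogenize these relations and add them.

Write $P^{ij}(\lambda)=\sum_n\lambda^nP^{ij}_n/n!$. We also add the finitely many relations
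\begin{equation}\label{jac}
P^{ij}(\lambda)=-P^{ji}(-\lambda-D),\qquad[x^i{}_\lambda P^{jk}(\mu)]-[x^j{}_\mu P^{ik}(\lambda)]=[P^{ij}(\lambda)_{\lambda+\mu}x^k],
\end{equation}
and the second of them with $m^\alpha$ in place of $x^k$. They already hold after multiplication by $\hbar$, so they change nothing at $\hbar=1$.

We obtain a finitely presented vertex algebra $\cA$ over $\C[\hbar]$ and a finitely presented module $\cM$. Both are graded by degree, and they specialize to $W$ and $M$ at $\hbar=1$. Let $S=\C[x^i_n:n<0]$ be the free commutative vertex algebra on the $x^i$. Let $S_M=\bigoplus_\alpha Sm^\alpha$, with the nonnegative modes acting as zero.

\begin{lemma}\label{lift}
There are a vertex algebra $\tilde\cA$ over $\C[\hbar]$ generated by the $x^i$, and an $\tilde\cA$-module $\tilde\cM$ generated by the $m^\alpha$, with the following properties.
\begin{enumerate}
\item The first and third families in \eqref{pres} hold.
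\item $\tilde\cA/\hbar\tilde\cA=S$ and $\tilde\cM/\hbar\tilde\cM=S_M$.
\item There are surjections $p:\tilde\cA\to\cA$ and $p:\tilde\cM\to\cM$, preserving the generators, whose kernels are the kernels of multiplication by $\hbar$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak L=\bigoplus_i\C[D]x^i\oplus\iota(\cA)$, where $\iota(\cA)$ is a copy of $\cA$. Define
$$[x^i{}_\lambda x^j]=\iota(P^{ij}(\lambda)),\qquad[x^i{}_\lambda\iota(a)]=\iota([x^i{}_\lambda a]),\qquad[\iota(a)_\lambda\iota(b)]=\iota(\hbar[a_\lambda b]).$$
By \eqref{jac}, this is a Lie conformal algebra. Its enveloping vertex algebra is $U(\mathfrak l_-)$, where $\mathfrak l_-$ is the Lie algebra of negative modes. It maps to $\cA$ by $p(x^i)=x^i$ and $p(\iota(a))=\hbar a$. It also maps onto $S$, with kernel $\mathfrak i_-U(\mathfrak l_-)$, where $\mathfrak i_-$ is spanned by the negative modes of $\iota(\cA)$.

Since $U(\mathfrak l_-)$ is free over $U(\mathfrak i_-)$, there is a well-defined linear map $\varrho:\mathfrak i_-U(\mathfrak l_-)\to\cA$ with
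$$\varrho(\iota(a)_nv)=a_np(v)\qquad(n<0).$$
It commutes with $D$ and with $\mathfrak l_-$. Induction on the length of $v$ shows that the same formula holds for $n\ge0$. Hence $\varrho$ commutes with all modes, and $\ker\varrho$ is an ideal.

Put $\tilde\cA=U(\mathfrak l_-)/\ker\varrho$, and let $\hbar$ act by $\iota(\one)_{-1}$. In $\tilde\cA$ we have $\hbar v=\iota(p(v))$, and $\iota$ is injective. This gives all the assertions for $\tilde\cA$.

The construction used only \eqref{jac} and the first family in \eqref{pres}. So it also applies to $\cA\ltimes\cM[D]$, with generators $x^i$ and $m^\alpha$. Here $\cM[D]=\cM((y))/\cM[[y]]$, the fields are $Y(a,z+y)$, the translation operator is $\partial_y$, and $\cM$ is identified with $\cM y^{-1}$. In the resulting algebra, let $\tilde\cM$ be the $\tilde\cA$-submodule generated by the $m^\alpha$. Modulo $\hbar\tilde\cM$, the modes commute and the nonnegative ones kill $m^\alpha$. The remaining monomials are linearly independent modulo $\hbar$. Thus $\tilde\cM/\hbar\tilde\cM=S_M$.
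\end{proof}

\subsection{The module of relations}
Let $\cK\subset\tilde\cA$ and $\cK_M\subset\tilde\cM$ be the kernels of $p$. They are killed by $\hbar$, so they are modules for the commutative vertex algebra $S$. The ideal $\cK$ is generated by the finitely many defining relations of $\cA$. Among them are $r_i=(x^i_{-1})^l\one-\hbar P^i$. The module $\cK_M$ is generated by the vectors $j_nv$, $j\in\cK$, $v\in\tilde\cM$, and by finitely many other vectors.

Let $\mathcal Q$ be the quotient of $\cK_M$ by the span of
$$x^i_nk\quad\text{and}\quad j_nv\qquad(n\le-2,\ k\in\cK_M,\ j\in\cK,\ v\in\tilde\cM).$$
By the commutator formula, $\mathcal Q$ is a module for the polynomial ring $\C[x^i_{-1}]$. Let $\mathcal Q_0$ be the kernel of the natural map $\mathcal Q\to S_M/C_2(S_M)$.

\begin{lemma}\label{Q0}
The space $\mathcal Q_0$ is finite-dimensional.
\end{lemma}
\begin{proof}
Let $k$ belong to $\cK$ or $\cK_M$, and let $n\ge0$. Then $k'=x^i_nk$ is divisible by $\hbar$, and $\hbar r_i=0$. Hence
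$$Y(x^i,z)^lk'=Y(r_i,z)k'=0 .$$
The modes of $x^i$ commute, and a Laurent series over a reduced ring cannot be nilpotent unless it is zero. So all these modes act nilpotently on $k'$. It follows that $k$ generates a finite-dimensional space under the nonnegative modes of the $x^i$.

Therefore $\cK$ is generated, under $D$ and the negative modes, by a finite-dimensional space $\cK^0$ which is stable under the nonnegative modes. By the iterate and commutator formulas, each $j_nv$ is a combination of monomials in the negative modes of the $x^i$ applied to vectors $w_{n'}m^\alpha$, $w\in\cK^0$. These vectors vanish for large $n'$, and they are zero in $\mathcal Q$ for $n'\le-2$. The other generators of $\cK_M$ span a finite-dimensional space under the nonnegative modes. Thus $\mathcal Q$ is finitely generated over $\C[x^i_{-1}]$, and so is its submodule $\mathcal Q_0$.

Let $k\in\cK_M$ represent an element of $\mathcal Q_0$. Modulo $\hbar\tilde\cM$, it is a sum of vectors $x^j_nv$ with $n\le-2$. In $\mathcal Q$ we then have
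$$(x^i_{-1})^lk=(r_i)_{-1}k=\sum(r_i)_{-1}x^j_nv=0,$$
where the last step is the commutator formula. So every $x^i_{-1}$ acts nilpotently on $\mathcal Q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}]
Form $\Omega(\cA,\cM)$ and $\Omega(\tilde\cA,\tilde\cM)$ over $\C[\hbar]$, and let $H$ be the kernel of $d$ on the first.

First we note that $d$ is injective on $\Omega(S,S_M)=\Omega(\tilde\cA,\tilde\cM)/\hbar$. By \eqref{A2}, this space is spanned by the symbols $x^i_{[n]}\otimes v$. By \eqref{A1}, these satisfy the Koszul relations. The $x^i_n$, $n\le-2$, form a regular sequence on $S_M$, so there are no nonzero cycles.

Let $\zeta\in H$ and lift it to $\tilde\zeta\in\Omega(\tilde\cA,\tilde\cM)$. Then $d\tilde\zeta\in\cK_M$ defines an element of $\mathcal Q_0$. Suppose that this element is zero. We can then change the lift by symbols $x^i_{[n]}\otimes k$ and $j_{[n]}\otimes v$ so that $d\tilde\zeta=0$.

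By the previous paragraph, $\tilde\zeta=\hbar\tilde\zeta'$ for some $\tilde\zeta'$. Since $\hbar\,d\tilde\zeta'=0$, Lemma \ref{lift} gives $p(d\tilde\zeta')=0$. Thus $\zeta\in\hbar H$.

It follows that $\dim H/\hbar H\le\dim\mathcal Q_0<\infty$. The module $H$ is nonnegatively graded by degree, so it is finitely generated over $\C[\hbar]$. Specialization at $\hbar=1$ is exact on graded modules, and it takes $H$ to the kernel of $d$ on $\Omega(W,M)$.
\end{proof}

\end{document}
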